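\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\ob}{\mathfrak o}
\newcommand{\bb}{\mathbf b}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title{Polynomial equidistribution without arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that unipotent flows on the frame bundle of any non-arithmetic hyperbolic manifold of finite volume and dimension $n\geq3$ equidistribute at a polynomial rate. The only obstructions are the cusps and the finitely many maximal totally geodesic submanifolds.

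The argument combines entropy inequalities, a Markov chain which resamples the past of a geodesic, the superrigidity theorem of Bader, Fisher, Miller and Stover, and exponential mixing.
\end{abstract}
\maketitle

\section{Introduction}

By Ratner's theorems \cite{Ra1,Ra2}, every orbit of a one-parameter unipotent group on a finite volume quotient $G/\Gamma$ equidistributes in a periodic orbit of an intermediate subgroup. Shah \cite{Sh} proved the corresponding statement for expanding translates of a piece of an orbit. Neither proof gives a rate. For horospherical groups a polynomial rate follows from mixing \cite{KM}.

Lindenstrauss, Mohammadi and Wang \cite{LMW1,LMW2}, building on \cite{LM}, obtained a polynomial rate beyond the horospherical case, on arithmetic quotients of $\SL_2(\mathbb C)$ and $\SL_2(\R)\times\SL_2(\R)$. Further arithmetic quotients have since been treated by Yang \cite{Ya}, Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY}, Lin \cite{Lin}, and Lindenstrauss, Mohammadi and Yang \cite{LMY}.

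In these works arithmeticity enters through a closing lemma, which turns many approximate returns into a periodic orbit. For a non-arithmetic lattice one obtains only a point with a large stabilizer, and this stabilizer may have infinite covolume. Such points therefore appear as an additional obstruction in \cite[Thm.~1.3]{LMW1}. Solan \cite{So} proved that in $\SL_2(\mathbb C)/\Gamma$ the critical exponents of these thin stabilizers stay away from $1$. He announced that polynomial equidistribution for non-arithmetic lattices in $\SL_2(\mathbb C)$ would be deduced in a sequel.

Non-arithmetic hyperbolic manifolds exist in every dimension \cite{GPS}. In dimension at least four they account for almost all commensurability classes \cite{GL}. In these dimensions the $\SL_2$ attached to the flow is no longer maximal: it has a positive dimensional centralizer, and there are continuous families of intermediate subgroups. To our knowledge no polynomial rate was known for a one-parameter unipotent flow on any of these spaces. In this paper we prove one for all of them.

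\medskip

Let $n\geq3$, and let $G=\SO_0(n,1)$ act on $\R^{n,1}$ and on the hyperboloid $\HH^n\subset\R^{n,1}$. Throughout, $\Gamma<G$ is a \emph{non-arithmetic} lattice, $X=G/\Gamma$, and $m_X$ is the invariant probability measure on $X$. We fix a right invariant Riemannian metric on $G$, and write $\|f\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant of a function on $X$.

Fix $o\in\HH^n$ and a subspace $\Pi\ni o$ of signature $(2,1)$. Let $H=\SO_0(\Pi)<G$, with its standard one-parameter subgroups $a_t,u_r,u_r^-$, so that $a_tu_ra_{-t}=u_{e^tr}$. Every one-parameter unipotent subgroup of $G$ is conjugate to $U=\{u_r\}$. A point $g\Gamma$ is a frame based at $g^{-1}o$, and its $H$-orbit sweeps out the geodesic plane $g^{-1}\Pi\cap\HH^n$.

By Bader, Fisher, Miller and Stover \cite[Thm.~1.1]{BFMS} (see also \cite{MM} for $n=3$), $\Gamma\backslash\HH^n$ has only finitely many maximal proper totally geodesic immersed submanifolds of finite volume and dimension at least $2$. An \emph{obstacle} $\ob\subset\HH^n$ is a set of one of the following two kinds, and to each we attach a vector $\phi_\ob(g)$.
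\begin{itemize}
\item A lift $\HH^n\cap W$ of one of these submanifolds. Then $\phi_\ob(g)\in\mathrm{Hom}(W^\perp,\Pi)$ sends $w$ to the orthogonal projection of $gw$ to $\Pi$.
\item A member $\{p:|\langle p,w\rangle|\leq1\}$, with $w$ a null vector, of a fixed $\Gamma$-invariant family of disjoint horoballs centered at the cusps. Then $\phi_\ob(g)$ is the orthogonal projection of $gw$ to $\Pi$.
\end{itemize}
The spaces $W^\perp$ are Euclidean, and we fix a Euclidean norm on $\Pi$. Put
\[
\varrho(g\Gamma)=\min\bigl\{1,\ \min_\ob\|\phi_\ob(g)\|\bigr\},\qquad Y=\{\varrho=0\}.
\]
Thus $Y$ consists of the frames whose plane lies in a proper totally geodesic submanifold of finite volume. On compact sets $\varrho$ is comparable to the distance from $Y$, and $\varrho$ tends to $0$ in the cusps.

\begin{thm}\label{thm:translates}
There are $\kappa,C>0$, depending only on $X$, with the following property. For all $x\in X$ and $e^t\geq R\geq2$, one of these two statements is true.
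\begin{enumerate}
\item Every bounded Lipschitz function $f$ satisfies
\[
\Bigl|\int_0^1f(a_tu_rx)\dd r-\int f\dd m_X\Bigr|\leq C\|f\|_\Lip R^{-\kappa}.
\]
\item $\varrho(x)\leq Re^{-t}$.
\end{enumerate}
\end{thm}

In particular, for \emph{every} $x\notin Y$ the error is $O((e^t\varrho(x))^{-\kappa})$, and no Diophantine condition is needed. The case $n=3$ is essentially the statement announced in \cite{So}. For long orbits we have the following.

\begin{thm}\label{thm:orbits}
There are $\kappa,C>0$, depending only on $X$, with the following property. For all $x=g\Gamma\in X$ and $T\geq R\geq2$, one of these two statements is true.
\begin{enumerate}
\item Every bounded Lipschitz function $f$ satisfies
\[
\Bigl|\frac1T\int_0^Tf(u_rx)\dd r-\int f\dd m_X\Bigr|\leq C\|f\|_\Lip R^{-\kappa}.
\]
\item There is a single obstacle $\ob$ such that $\dist((u_rg)^{-1}o,\ob)\leq\ln R$ for all $r\in[0,T]$.
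\end{enumerate}
\end{thm}

If $X$ is compact and $Y$ is empty, there are no obstacles, and all orbits equidistribute with the uniform error $O(T^{-\kappa})$. One step of the proof is a compactness argument, so we do not compute $\kappa$. We do not treat lattices in $\mathrm{SU}(n,1)$.

\medskip

We keep the general scheme of \cite{LMW1}: a closing lemma gives non-concentration, the dimension is then raised almost to $\dim X$, and mixing concludes. The first two steps are carried out differently.

In \S\ref{sec:closing} we show that the translates cannot concentrate in a cover $G/\Delta$ with $\Delta$ not Zariski dense. Otherwise their entropy would grow sublinearly, and a limit would be an $H$-invariant measure forbidden by superrigidity. The idea of obtaining such a measure from large entropy and applying \cite{BFMS} to it is due to Solan \cite{So}. An escape argument in the style of \cite{EMO,BG} then shows that the backward endpoint of the geodesic avoids all hypersurfaces of bounded degree.

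In \S\ref{sec:dimension} we use no projection theorem. At a well chosen scale, the past of the geodesic is almost independent of its future and its frame. We can therefore alternately resample the past and move along $U$, at a small cost in relative entropy. These moves reach almost full dimension at once, and intermediate subgroups never have to be identified.

To pass from one good time to all later times we use an entropy inequality (\S\ref{sec:monotone}). It is modeled on that of Margulis and Tomanov \cite{MT} and on the subcritical multislicing estimates of B\'enard and He \cite{BH1,BH2}.

\section{Some preliminaries}

From now on logarithms and entropies are in base $2$, and $a=a_{\ln2}$. Implied constants, and positive constants $c,C$ which may change from line to line, depend only on $X$ unless stated otherwise.

Write $\g=\g_+\oplus\g_0\oplus\g_-$, where $\Ad(a)$ acts by $2,1,\frac12$. Let $N^\pm=\exp\g_\pm$, and let $P^+$ be the normalizer of $N^+$. Put $d=\dim P^+=n-1+\dim\g_0$. If $u_r=\exp(rE)$, then $\mathrm{ad}(E)^2:\g_-\to\g_+$ is bijective. Let $\eta_0\in\partial\HH^n$ be the fixed point of $P^+$, and put $\eta(g)=g^{-1}\eta_0$. This is the backward endpoint of the geodesic through $g$.

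\subsection*{Geometry}
Define $\varrho_\infty\geq\varrho$ in the same way as $\varrho$, using horoballs only. We have
\begin{equation}\label{eq:phi}
\phi_\ob(hg)=h\phi_\ob(g)\quad(h\in H),\qquad 1+\|\phi_\ob(g)\|\asymp e^{\dist(g^{-1}o,\ob)}.
\end{equation}
By reduction theory there is $A\geq1$ with the following properties.
\begin{itemize}
\item Each $x$ has a measurably chosen representative $\tilde x\in G$ with $\|\tilde x\|\ll\varrho_\infty(x)^{-A}$.
\item The injectivity radius at $x$ is $\gg\varrho_\infty(x)^A$, and $\mathrm{Stab}(x)$ has $O(\varrho_\infty(x)^{-A})$ elements in the unit ball of $G$.
\item The number of obstacles with $\|\phi_\ob(\tilde x)\|\leq B$ is $O_B(\varrho_\infty(x)^{-A})$, and $O_B(1)$ of them are horoballs.
\end{itemize}
The last item follows by comparing volumes in a ball around $\tilde x^{-1}o$.

\subsection*{Arithmetic}
By local rigidity (see \cite{GR}), a conjugate of $\Gamma$ has entries in a number field $K\subset\R$. We assume that $\Gamma$ itself does. At each place $v$ of $K$ we have
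\[
\log\|\gamma\|_v\ll1+\log\|\gamma\|\qquad(\gamma\in\Gamma),
\]
and the left side is at most $0$ outside a fixed finite set of places. Indeed, following the geodesic from $o$ to $\gamma o$, one writes $\gamma$ as a product of $O(1+\log\|\gamma\|)$ generators and of elements $p_i$ of finitely many cusp stabilizers, with $\sum(1+\log\|p_i\|)\ll1+\log\|\gamma\|$. The cusp stabilizers are virtually unipotent, so the bound holds for each $p_i$.

The product formula now gives \emph{Liouville's inequality}. Evaluate a fixed rational polynomial at the entries of elements of $\Gamma$ of norm $2^{O(\tau)}$, with $\tau\geq1$. Then the value is either $0$ or at least $2^{-O(\tau)}$ in absolute value.

We use the following case of \cite[Thm.~1.6]{BFMS}. The compatibility hypothesis of that theorem is verified for these groups in \cite[\S3]{BFMS}.

\begin{thm}[Bader--Fisher--Miller--Stover]\label{thm:BFMS}
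Let $k$ be a local field of characteristic $0$, and let $\mathbf G$ be the adjoint group of $\SO(n,1)$. Let $\rho:\Gamma\to\mathbf G(k)$ be a homomorphism with unbounded, Zariski dense image, and let $V$ be a faithful irreducible representation of $\mathbf G$ over $k$. If $(G\times\mathbf P(V))/\Gamma$ carries an $H$-invariant measure which projects to $m_X$, then $\rho$ extends to a continuous homomorphism on $G$.
\end{thm}

This is the only form in which we need it.

\begin{lem}\label{lem:bundle}
There is a compact metrizable $\Gamma$-space $\mathsf P$ with two properties.
\begin{enumerate}
\item Every subgroup $\Delta<\Gamma$ which is not Zariski dense fixes a point of $\mathsf P$.
\item No $H$-invariant measure on $Z=(G\times\mathsf P)/\Gamma$ projects to $m_X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the representation of $\mathbf G$ on traceless symmetric $2$-tensors, which is faithful and absolutely irreducible. As $\Gamma$ is not arithmetic, it is unbounded at some place of its adjoint trace field other than the identity place. Extend this place to a place $v$ of $K$. Let $k$ be the compositum of all extensions of $K_v$ of degree at most $\dim V$. This is a local field.

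The resulting homomorphism $\rho:\Gamma\to\mathbf G(k)$ has unbounded, Zariski dense image. It does not extend to $G$. This is clear if $v$ is finite. If $k=\mathbb C$, an extension would preserve adjoint traces, and $v$ would lie over the identity place. So (2) holds for $\mathsf P=\mathbf P(V(k))$.

If $\Delta$ is not Zariski dense, it preserves a proper nonzero subspace $W\subset\R^{n,1}$ \cite{CG}. If $W$ is nondegenerate, $\Delta$ fixes the traceless part of the orthogonal projection onto $W$. Otherwise $W\cap W^\perp=\R w$ is a null line, and $\Delta$ preserves the line through $w\otimes w$. Thus $\Delta$ has a nonzero joint eigenspace in $V$. There are at most $\dim V$ joint eigenspaces, and they are permuted by the Galois group of $K$. Hence each is defined over an extension of degree at most $\dim V$, and (1) follows.
\end{proof}

\subsection*{Entropy at a scale}
We write $\sH$ for Shannon entropy and $\sI$ for mutual information. We use that $\sH(\xi\mid\xi')\leq\E\log N$ whenever $\xi'$ leaves $N$ possibilities for $\xi$. We also use the variational inequality
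\begin{equation}\label{eq:DV}
\E_PF\leq\KL(P\|Q)+\log\E_Q2^F
\end{equation}
for relative entropy. If $v\in[0,2]$ and $y$ are random variables, $\KL(v|y)$ denotes the expected relative entropy of the law of $v$ given $y$ with respect to the uniform law on $[0,2]$.

A triple $\bb=(p,s,q)$ of nonnegative integers is \emph{admissible} if $s\leq p+q$. Multiply the norms on $\g_+,\g_0,\g_-$ by $2^p,2^s,2^q$, and let $d_\bb$ be the resulting right invariant metric. In these norms the Lie bracket is bounded uniformly in $\bb$. So there is a small $r_0>0$ such that $\exp$ is uniformly bi-Lipschitz on balls of radius $100r_0$, and the metrics are uniformly doubling at bounded radii.

Let $\Delta<\Gamma$. Choose a maximal $r_0$-separated set in $(G/\Delta,d_\bb)$, and let $[z]_\bb$ denote the Voronoi cell of $z$. For a random point $z$ with bounded range put
\[
\sH(z;\bb)=\sH([z]_\bb),\qquad\sH(z;s)=\sH(z;s,s,s),\qquad[z]_s=[z]_{(s,s,s)}.
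\]
We evaluate $\varrho$ on $G/\Delta$ through the projection to $X$. The following hold uniformly in $\Delta$.

\begin{enumerate}
\item[(E1)] Changing the separated set, or moving $z$ by a bounded $d_\bb$-distance, changes $\sH(z;\bb)$ by $O(1)$. Translation by a bounded element of $G$ changes $\sH(z;s)$ by $O(1)$.
\item[(E2)] If $\bb\leq\bb'$ coordinatewise, then $\sH(z;\bb')-\sH(z;\bb)$ lies between $-O(1)$ and
\[
(n-1)(p'-p+q'-q)+(s'-s)\dim\g_0+O(1).
\]
\item[(E3)] $\sH(a^\tau z;p,s,q)=\sH(z;p+\tau,s,q-\tau)+O(1)$ for $0\leq\tau\leq q$.
\item[(E4)] If $\bb_0\leq\bb,\bb'$, and $\bb\vee\bb'$ is the coordinatewise maximum, then
\[
\sH(z;\bb)+\sH(z;\bb')\geq\sH(z;\bb\vee\bb')+\sH(z;\bb_0)-\E\log N(z)-O(1).
\]
Here $N(z)$ is the number of $(\bb\vee\bb')$-cells which meet $[z]_\bb\cap[z]_{\bb'}$. We have $N(z)\ll\varrho(z)^{-A}$, and $N(z)\ll1$ if the injectivity radius at $z$ exceeds $2^{-\min\bb_0}$.
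\item[(E5)] If $\Delta=\Gamma$, then $\sH(z;0)\ll1+\E\log(1/\varrho(z))$.
\end{enumerate}

Items (E1), (E2) and (E5) follow by counting cells, and (E3) holds because $a^\tau$ is an isometry between the two metrics. The inequality in (E4) is submodularity of entropy. For the bounds on $N(z)$, write a point of $[z]_\bb\cap[z]_{\bb'}$ as $gz=g'z$, with $g$ and $g'$ in small balls for $d_\bb$ and $d_{\bb'}$. Then $g'^{-1}g$ is an element of $\mathrm{Stab}(z)$ in a small $d_{\bb_0}$-ball. Once this element is fixed, $g$ is determined up to a bounded $d_{\bb\vee\bb'}$-distance.

\subsection*{The random process}
Given $x$ and $r\in[0,1)$, put $r_t=2^{-t}\lfloor2^tr\rfloor$ for integers $t\geq0$, and
\[
z_t=a^tu_rx,\qquad y_t=a^tu_{r_t}x.
\]
Then $z_t=u_{v_t}y_t$ with $v_t=2^t(r-r_t)\in[0,1)$. If $r$ is uniform on $[0,1)$, then $(y_t)$ is a Markov chain.

More often $r$ will be uniform on a set $\Omega\subset[0,1)$ of positive measure. Let $\delta_j=1-\sH(r_j\mid r_{j-1})\geq0$ be the entropy defect of the $j$-th binary digit. The chain rule gives
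\begin{equation}\label{eq:defect}
\sum_j\delta_j\leq\log(1/|\Omega|),\qquad\KL(v_t|y_t)\leq1+\log(1/|\Omega|).
\end{equation}

\section{Large dimension implies equidistribution}

The decay of matrix coefficients on $X$ (see \cite[\S2.4]{KM}) and a standard smoothing give $c_0\in(0,1)$ such that
\begin{equation}\label{eq:mix}
\Bigl|\int f(u_rx)f(x)\dd m_X\Bigr|\ll(1+|r|)^{-c_0}\|f\|_\Lip^2
\end{equation}
for real $f$ of mean zero. We state the final step of the proof in contrapositive form.

\begin{prop}\label{prop:end}
There is $\ve_0>0$ such that the following holds for all large $S$, with $\tau=\lfloor S/2\rfloor$. Let $f$ be real, with $\int f\dd m_X=0$ and $\|f\|_\Lip\leq1$, and put
\[
f^*(z)=\sup_{0\leq v\leq1}\Bigl|\int_{-v}^{1-v}f(a^\tau u_rz)\dd r\Bigr|.
\]
Let $z$ be a random point of $X$ with $\E\log(1/\varrho(z))\leq\ve_0S$ and $f^*(z)\geq2^{-\ve_0S}$ almost surely. Then $\sH(z;S)<(\dim G-\ve_0)S$.
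\end{prop}

\begin{proof}
Put $\lambda=2^{-\ve_0S}$. For fixed $v$, \eqref{eq:mix} shows that the integral has squared $L^2$-norm $O(2^{-c_0\tau})$. Let $v$ run through a $\lambda/8$-net. Chebyshev's inequality then gives
\[
m_X\{f^*\geq\lambda/2\}\ll\lambda^{-3}2^{-c_0\tau}\ll2^{-c_0S/4}.
\]
Since $f^*$ is $O(2^\tau)$-Lipschitz, this set contains the ball of radius $2^{-S}$ around every value of $z$.

Call $z$ deep if $\varrho(z)<2^{-S/(2A)}$. The values of $z$ which are not deep lie in $O(2^{(\dim G-c_0/4)S})$ cells of scale $S$. By Markov's inequality, $z$ is deep with probability at most $\frac12$. Condition on whether $z$ is deep, and use (E2) and (E5) on the deep part. This gives
\[
\sH(z;S)\leq(\dim G-c_0/8)S+O(\ve_0S+1),
\]
which proves the claim if $\ve_0$ is small.
\end{proof}

\section{Avoiding the obstacles}

The next proposition is proved with a Margulis function, as in \cite{EMM,Ath,MO}.

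\begin{prop}\label{prop:rec}
Let $x\in X\setminus Y$.
\begin{enumerate}
\item For all $t\geq0$ we have $\int_0^1\varrho(z_t)^{-c}\dd r\ll1+2^{-ct}\varrho(x)^{-C}$.
\item Let $r$ be uniform on $\Omega$, and put $\mathsf e=1+\log(1/|\Omega|)+\log(1/\varrho(x))$. Then $\E\log(1/\varrho(z_t))\ll\mathsf e$ for all $t$. Moreover, for $0<\epsilon<1$ and $T\geq1$,
\[
\sum_{t\leq T}\PP(\varrho(z_t)<\epsilon)\ll\epsilon^cT+\mathsf e.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi$ be a nonzero vector in a sum of at most $n$ copies of $\Pi$. The top weight component of $u_r\phi$ is a quadratic polynomial in $r$ whose coefficients have norm $\asymp\|\phi\|$. Hence
\[
\int_0^1\|a^\tau u_r\phi\|^{-1/3}\dd r\ll2^{-\tau/3}\|\phi\|^{-1/3}.
\]
Fix $\tau$ large, and let $Q$ be the transition operator of the chain $(y_{j\tau})_j$. Let $F_\infty(x)$ be the sum of $\|\phi_\ob(\tilde x)\|^{-1/3}$ over horoballs with $\|\phi_\ob(\tilde x)\|\leq1$. Let $F_Y$ be the same sum over the other obstacles. By the count of nearby obstacles in \S2,
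\[
QF_\infty\leq\tfrac12F_\infty+C,\qquad QF_Y\leq\tfrac12F_Y+C\varrho_\infty^{-A}.
\]
Put $\theta=1/(3A)$. By concavity, $QF_Y^\theta\leq2^{-\theta}F_Y^\theta+C(1+F_\infty)$. So for $B$ large, the function $F=F_Y^\theta+B(1+F_\infty)$ satisfies
\[
QF\leq\lambda F+C\quad\text{with }\lambda<1,\qquad\varrho^{-c}\ll F\ll\varrho^{-C}.
\]
By \eqref{eq:phi}, bounded elements of $H$ change $\varrho$ by bounded factors. Iteration now gives (1), and (1) with Jensen's inequality gives the first claim of (2).

For $M$ large, put $F_M=F+M$. Then $QF_M\leq(1+C/M)F_M$ everywhere. Where $F\geq M$ we have $QF_M\leq\lambda'F_M$, with $\lambda'<1$ independent of $M$. Let $N_J$ be the number of $j<J$ with $F(y_{j\tau})\geq M$. For $r$ uniform on $[0,1)$, the process $F_M(y_{J\tau})\lambda'^{-N_J}(1+C/M)^{-J}$ is a supermartingale. Hence
\[
\int_0^1\lambda'^{-N_J}\dd r\leq e^{CJ/M}(1+F(x)).
\]
Restrict the integral to $\Omega$ and apply Jensen's inequality. This gives $\E N_J\ll J/M+\mathsf e$, which is the second claim.
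\end{proof}

For long orbits we need a linearization estimate, in the manner of Dani and Margulis \cite{DM}.

\begin{prop}\label{prop:lin}
Let $g\in G$, $j\geq0$ and $T>0$. Suppose that every obstacle satisfies $\max_{r\in[0,T]}\|a^{-j}u_r\phi_\ob(g)\|\geq1$. Then for $0<\epsilon<1$,
\[
|\{r\in[0,T]:\varrho(a^{-j}u_rg\Gamma)<\epsilon\}|\ll\epsilon^cT.
\]
\end{prop}

\begin{proof}
For each $\ob$, consider the components $I$ of the set $\{r\in[0,T]:\|a^{-j}u_r\phi_\ob(g)\|<1\}$. The vector is a quadratic polynomial in $r$, and its norm has supremum $1$ on $I$. So the part of $I$ where the norm is less than $\epsilon$ has measure $O(\epsilon^{1/2}|I|)$.

The intervals coming from horoballs have bounded overlap. Therefore the set $\mathcal T$ of $r$ with $\varrho_\infty(a^{-j}u_rg\Gamma)<\lambda$ has measure $O(\lambda^{1/2}T)$. Take $\lambda=\epsilon^{1/(4A)}$.

By the maximal inequality, the intervals having at least half their measure in $\mathcal T$ cover a set of measure $O(\lambda^{1/2}T)$. Outside $\mathcal T$ the overlap of all the intervals is $O(\lambda^{-A})$. So the remaining intervals have total length $O(\lambda^{-A}T)$, and they contribute $O(\epsilon^{1/2}\lambda^{-A}T)=O(\epsilon^{1/4}T)$.
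\end{proof}

\section{Dimension is not lost}\label{sec:monotone}

For a random point $z$ of $G/\Delta$ put
\[
\Phi_S(z)=\frac1S\sum_{S<s\leq2S}\sH(z;s).
\]

\begin{prop}\label{prop:mono}
Let $\Delta<\Gamma$, and let $z=u_vy$ be a random point of $G/\Delta$ with bounded range, where $v\in[0,2]$. For $S$ large and $1\leq\tau\leq S/2$,
\[
\Phi_S(a^\tau z)\geq\Phi_S(z)-O\Bigl(1+\KL(v|y)+\frac{\tau^2}S+\tau\,\PP\bigl(\varrho(z)<2^{-S/(3A)}\bigr)\Bigr).
\]
The implied constant does not depend on $\Delta$.
\end{prop}

\begin{proof}
Call $z$ deep if $\varrho(z)<2^{-S/(3A)}$, and put $\mathcal E=1+\KL(v|y)+\tau\PP(z\text{ is deep})$. Define
\begin{align*}
\alpha(s)&=\sH(z;s+\tau,s,s)-\sH(z;s),\\
\beta(s)&=\sH(z;s+\tau)-\sH(z;s+\tau,s+\tau,s).
\end{align*}
Both are $O(\tau)$ by (E2).

Let $S<s\leq2S$. Apply (E4) with $\bb=(s+\tau,s,s-\tau)$, $\bb'=(s,s,s)$ and $\bb_0=(s,s,s-\tau)$. Here $N(z)\ll2^{O(\tau)}$ always, and $N(z)\ll1$ unless $z$ is deep. Together with (E3) this gives
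\[
\sH(a^\tau z;s)\geq\sH(z;s)+\alpha(s)-\beta(s-\tau)-O(\mathcal E).
\]
After averaging over $s$, replacing $\beta(s-\tau)$ by $\beta(s)$ costs $O(\tau^2/S)$. So it suffices to prove
\begin{equation}\label{eq:ab}
\beta(s)\leq\alpha(s)+O(\mathcal E).
\end{equation}

Let $v'$ be a copy of $v$, conditionally independent of it given $y$. Put $w=v'-v$ and $z'=u_wz=u_{v'}y$. Then $z'$ has the same law as $z$. Given $(y,v)$, the law of $w$ has expected relative entropy $\KL(v|y)+1$ with respect to the uniform law on $[-2,2]$. Therefore $\sI(w;z)\ll\mathcal E$. Applying \eqref{eq:DV} to $\frac12\log(1/|w|)$ also gives $\E\log(2/|w|)\ll\mathcal E$.

Put $\mathsf c=[z]_{(s+\tau,s+\tau,s)}$ and $\mathsf c'=[z']_{(s+\tau,s,s)}$. The pair $(\mathsf c,w)$ determines $[z']_s$ up to $O(1)$ choices. Hence
\[
\beta(s)\leq\sH([z]_{s+\tau}\mid\mathsf c,w)+O(\mathcal E)\leq\alpha(s)+\sH([z]_{s+\tau}\mid\mathsf c,\mathsf c',w)+O(\mathcal E).
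\]
To bound the last entropy, suppose that $z$ is not deep. Any point consistent with $(\mathsf c,\mathsf c',w)$ has the form $\exp(\xi)z$, where
\[
\xi_+,\ \xi_0=O(2^{-s-\tau}),\qquad\xi_-=O(2^{-s}).
\]
By injectivity at $z'$, the cell $\mathsf c'$ forces
\[
(\Ad(u_w)\xi)_+=\xi_++w[E,\xi_0]+\tfrac12w^2[E,[E,\xi_-]]=O(2^{-s-\tau}).
\]
Thus $\xi_-=O(w^{-2}2^{-s-\tau})$, which leaves $O((2/|w|)^{2n})$ possibilities for $[z]_{s+\tau}$. If $z$ is deep there are at most $2^{O(\tau)}$ possibilities. This proves \eqref{eq:ab}.
\end{proof}

\section{A closing lemma}\label{sec:closing}

In the arithmetic setting, concentration in a thin cover leads to a periodic orbit. Here it leads to a contradiction, unless the initial point is close to an obstacle.

\begin{prop}\label{prop:closing}
There is $\kappa_1>0$ such that the following holds for all large integers $T$. Let $\Delta<\Gamma$ be a subgroup which is not Zariski dense, and let $x\in G/\Delta$ satisfy $\varrho(x)\geq2^{-\kappa_1T}$. Then every ball $\mathsf B\subset G/\Delta$ of radius $1$ satisfies
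\[
|\{r\in[0,1):a^Tu_rx\in\mathsf B\}|\leq2^{-\kappa_1T}.
\]
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of data $(\Delta,x,\mathsf B,T)$, with $T\to\infty$, for which the set $\Omega$ in question satisfies
\[
\log(1/|\Omega|)+\log(1/\varrho(x))=o(T).
\]
We suppress the index of the sequence. Let $r$ be uniform on $\Omega$, and define $z_t,y_t\in G/\Delta$ as in \S2.

A fixed point of $\Delta$ in $\mathsf P$ gives a $G$-equivariant map $\iota:G/\Delta\to Z$, where $Z$ is the bundle of Lemma~\ref{lem:bundle}. Choose $t$ uniformly in $\{1,\dots,T\}$. By Proposition~\ref{prop:rec}(2), the laws of $\iota(z_t)$ and $\iota(y_t)$ are tight. Pass to limits $m'$ and $m''$. The measure $m'$ is $a$-invariant, and by the same proposition its projection to $X$ gives no mass to $Y$. Put
\[
m=\frac1{\ln2}\int_0^{\ln2}a_\omega m'\dd\omega.
\]
This measure is invariant under every $a_\omega$. We show that it is $H$-invariant.

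\emph{Step 1: invariance under $U$.} By \eqref{eq:defect}, $\sum\delta_j=o(T)$. By Pinsker's inequality, any fixed number of digits of $v_t$ are asymptotically uniform and independent of $y_t$, on average over $t$. Thus $m'=\int_0^1u_vm''\dd v$. Applying $a^j$ gives
\[
m'=2^{-j}\int_0^{2^j}u_va^jm''\dd v
\]
for all $j\geq0$. So $m'$, and hence $m$, is $U$-invariant.

\emph{Step 2: an information bound.} Let $\vartheta\in[0,1)$ and $\omega\in[0,\ln2]$ be uniform, independent of each other and of $r$. Let $\vartheta_j$ be the truncation of $\vartheta$ to $j$ binary digits. Fix a large $\tau$, put $S=\tau^2$, and define
\[
\hat z_t=u^-_\vartheta a_\omega z_t,\qquad I_t=\sI(\vartheta_\tau;[\hat z_t]_S).
\]
Given $\vartheta_\tau$, the point $\hat z_{t+\tau}$ has the law of the translate of $a^\tau\hat z_t$ by $u^-_{\vartheta_\tau}$. By (E1) and (E2),
\begin{equation}\label{eq:gain}
\Phi_S(\hat z_{t+\tau})\geq\Phi_S(a^\tau\hat z_t)+I_{t+\tau}-O(1).
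\end{equation}

We next apply Proposition~\ref{prop:mono} to $\hat z_t$. Let $v$ have the same first $3S$ digits as $v_t$, followed by independent uniform digits. Replacing $v_t$ by $v$ changes $\Phi_S(\hat z_t)$ and $\Phi_S(a^\tau\hat z_t)$ by $O(1)$. We also have $\KL(v|y_t)\leq1+\sum_{t<j\leq t+3S}\delta_j$.

Write $u^-_\vartheta a_\omega u_v=u_{\hat v}\,p$, with $p$ in the lower triangular subgroup of $H$. A computation in $\SL_2(\R)$ shows that $\hat v\in[0,2]$, and that $(\vartheta,\omega,v)\mapsto(\hat v,p)$ is a diffeomorphism on a neighborhood of the compact range of the parameters. By the chain rule for relative entropy, $\KL(\hat v|py_t)\leq\KL(v|y_t)+O(1)$. So Proposition~\ref{prop:mono} and \eqref{eq:gain} give
\[
I_{t+\tau}\leq\Phi_S(\hat z_{t+\tau})-\Phi_S(\hat z_t)+O\Bigl(1+\sum_{t<j\leq t+3S}\delta_j+\tau\PP\bigl(\varrho(z_t)<2^{-cS}\bigr)\Bigr).
\]

Sum this over $0\leq t\leq T-\tau$. For $T-\tau<t\leq T$, the point $\hat z_t$ lies in a ball of radius $O(\tau)$, because $z_T\in\mathsf B$. Hence $\Phi_S(\hat z_t)\ll S$ for these $t$, and the telescoping sum is $O(\tau S)$. Using Proposition~\ref{prop:rec}(2) we obtain
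\begin{equation}\label{eq:Ibound}
\limsup\frac1T\sum_{t\leq T}I_t\leq C,
\end{equation}
with $C$ \emph{independent of $\tau$}.

\emph{Step 3: invariance under $u^-$.} Let $\zeta$ have law $m$ and be independent of $\vartheta$. Let $\hat z_t'$ be the center of the cell $[\hat z_t]_S$. It differs from $\hat z_t$ by an element of $G$ within $O(2^{-S})$ of the identity.

Fix $j$. For $\tau\geq j$ and $t$ random, $\sI(\vartheta_j;\iota(\hat z'_t))$ is at most the average in \eqref{eq:Ibound}. Let $\tau\to\infty$ slowly along the sequence. Then $(\vartheta_j,\iota(\hat z_t'))$ converges in law to $(\vartheta_j,u^-_\vartheta\zeta)$. Mutual information is lower semicontinuous, so
\[
\sI(\vartheta_j;u^-_\vartheta\zeta)\leq C\qquad\text{for all }j.
\]

Expand the left side digit by digit with the chain rule. Since $m$ is $a$-invariant, each of the $j$ terms equals $\sI(\vartheta_1;u^-_\vartheta\zeta)$. This quantity therefore vanishes.

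Put $m_\lambda=\lambda^{-1}\int_0^\lambda u^-_\vartheta m\dd\vartheta$. We have shown that $m_{1/2}=u^-_{1/2}m_{1/2}$, and so $m_1=m_{1/2}$. As $am_\lambda=m_{\lambda/2}$, the measure $m_{2^j}$ does not depend on $j\in\mathbb Z$. Letting $j\to-\infty$ shows that it equals $m$. Letting $j\to+\infty$ shows that $m$ is invariant under every $u^-_\vartheta$.

\emph{Step 4: conclusion.} The projection of $m$ to $X$ is $H$-invariant and gives no mass to $Y$. By Ratner's theorem \cite{Ra1} its ergodic components are homogeneous. Any component other than $m_X$ lies over a proper totally geodesic submanifold of finite volume, to which the planes of its frames are tangent (see \cite[\S3]{BFMS}). Such a component is supported in $Y$. Hence $m$ projects to $m_X$, contrary to Lemma~\ref{lem:bundle}.
\end{proof}

We deduce that backward endpoints avoid hypersurfaces. A polynomial on the sphere $\partial\HH^n$ is called \emph{normalized} if its supremum norm is $1$.

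\begin{prop}\label{prop:nonconc}
For every $D$ there are $c,C>0$ with the following property. Let $x\in X$, $s\geq1$ and $t\geq C(s+\log(1/\varrho(x)))$. Then every normalized polynomial $F$ of degree at most $D$ satisfies
\[
|\{r\in[0,1):|F(\eta(\tilde y_t))|\leq2^{-s}\}|\leq C2^{-cs}.
\]
\end{prop}

\begin{proof}
All constants in this proof may depend on $D$, and $r$ is uniform on $[0,1)$. Define $\gamma_t\in\Gamma$ by $a^tu_{r_t}\tilde x=\tilde y_t\gamma_t$. Then $\eta(\tilde y_t)=\gamma_t\eta(\tilde x)$.

Let $V$ be the span of the $D$-th tensor powers of null vectors. It is an absolutely irreducible representation of $G$, defined over $\mathbb Q$. Polynomials of degree at most $D$ on the sphere correspond to linear forms on $V$. Write $\angle(w,W)$ for the sine of the angle between a line and a subspace of $V$, with $\angle(w,0)=1$. For subspaces of equal dimension put $\angle(W,W')=\max_{w\subset W}\angle(w,W')$.

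It suffices to prove the following for each $j<\dim V$. There are $c_j,C_j>0$ such that, for every line $w$ and every subspace $W$ of dimension $j$,
\begin{equation}\label{eq:ind}
\PP\bigl(\angle(\gamma_tw,W)\leq2^{-s}\bigr)\leq C_j2^{-c_js}\qquad\text{if }t\geq C_j(s+\log(1/\varrho(x))).
\end{equation}
This is trivial for $j=0$, and we proceed by induction. We may assume that $s$ is large.

Put $\tau=\lfloor\theta s\rfloor$ and $t'=t-\tau$, where $\theta$ is small in terms of $c_{j-1}$. Starting from $y_{t'}$, run two independent continuations of the chain for $\tau$ steps. Denote their endpoints by $y_t,y_t'$, and their group elements by $\gamma\gamma_{t'}$ and $\gamma'\gamma_{t'}$. By Cauchy--Schwarz, the square of the probability in \eqref{eq:ind} is at most the probability that the event occurs for both continuations.

Let $\kappa$ be a small multiple of $\kappa_1$. By Proposition~\ref{prop:rec}(1), we may discard an event of probability $O(2^{-c\kappa\tau})$ and assume that $\varrho\geq2^{-\kappa\tau}$ at $y_{t'},y_t,y_t'$. Then $\|\gamma\|,\|\gamma'\|\leq2^{O(\tau)}$, which leaves $2^{O(\tau)}$ possible pairs $(\gamma,\gamma')$. The line $\gamma_{t'}w$ is within $2^{O(\tau)-s}$ of both $\gamma^{-1}W$ and $W':=\gamma'^{-1}W$. There are two cases.

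\emph{Case 1: $\angle(\gamma^{-1}W,W')\geq2^{-s/2}$.} Consider the projection $\gamma^{-1}W\to W'^\perp$. Let $W_0\subset\gamma^{-1}W$ be the orthogonal complement of its top singular vector. Then $\dim W_0=j-1$ and
\[
\angle(\gamma_{t'}w,W_0)\leq2^{O(\tau)-s/2}\leq2^{-s/3}.
\]
Apply the induction hypothesis and sum over the pairs $(\gamma,\gamma')$. This case has probability at most $2^{O(\tau)-c_{j-1}s/3}$, which is $O(2^{-cs})$ for small $\theta$.

\emph{Case 2: $\angle(\gamma^{-1}W,W')<2^{-s/2}$.} Condition on $y_{t'}$ and $\gamma'$. Let $\Sigma$ be the set of elements $\gamma'^{-1}\gamma$ which can arise in this case, and let $\Delta=\langle\Sigma\rangle$. Each $\sigma\in\Sigma$ has norm $2^{O(\tau)}$ and satisfies $\angle(\sigma W',W')\leq2^{O(\tau)-s/2}$.

We claim that $\Delta$ is not Zariski dense. Otherwise, by Burnside's theorem, some words of length at most $(\dim V)^2$ in $\Sigma$ form a basis of $\mathrm{End}(V)$. By Liouville's inequality this basis has determinant at least $2^{-O(\tau)}$ in absolute value. Now take unit vectors $e\in W'$ and $e'\perp W'$. The linear form $\sigma\mapsto\sigma e\cdot e'$ has norm $1$, and it is at most $2^{O(\tau)-s/2}$ on each basis element. So the determinant is at most $2^{O(\tau)-s/2}$, a contradiction for small $\theta$.

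Run the continuation in $G/\Delta$, starting from $\tilde y_{t'}\Delta$. It ends at $\tilde y_t\gamma\Delta=\tilde y_t\gamma'\Delta$, which is within distance $O(\kappa\tau)$ of the fixed point $\gamma'\Delta$. Cover this neighborhood by $2^{O(\kappa\tau)}$ unit balls and apply Proposition~\ref{prop:closing}. The conditional probability of Case 2 is $O(2^{-\kappa_1\tau/2})$. This completes the induction.
\end{proof}

\section{Raising the dimension}\label{sec:dimension}

The following local lemma takes the place of a projection theorem. It uses the device of conditionally independent trials, familiar from entropic sumset theory \cite{Tao}, and Krener's accessibility argument \cite{Kr}. Note that $N^-g$ records everything about a frame except its past, while $\eta(g)$ records the past.

\begin{lem}\label{lem:chain}
There are a neighborhood $\mathcal N$ of the identity in $G$ and an integer $D$, depending only on $n$, with the following property. For all $\ve,c>0$ there is $\ve'>0$ such that the following holds for all large $L$.

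Let $y\in G$ and $v\in[0,2]$ be random, with $y$ and $z=u_vy$ in $\mathcal N$. Let $\mathsf x$ and $\mathsf y$ be the cubes of side $2^{-L}$, in local coordinates, which contain $N^-z\in N^-\backslash G$ and $\eta(z)=\eta(y)$. Suppose that
\begin{enumerate}
\item $\KL(v|y)\leq\ve'L$;
\item $\sI(\mathsf x;\mathsf y)\leq\ve'L$;
\item $\PP(|F(\eta(y))|\leq2^{-s})\leq2^{\ve'L-cs}$ for all $1\leq s\leq L$ and all normalized polynomials $F$ of degree at most $D$.
\end{enumerate}
Then $\sH(\mathsf x)\geq(d-\ve)L$.
\end{lem}

\begin{proof}
\emph{A family of flows.} The group $N^-$ acts simply transitively on the complement of one point of the sphere. So, given $\chi\in N^-\backslash G$ and any $\eta$ other than the forward endpoint of $\chi$, there is a unique $g\in\chi$ with $\eta(g)=\eta$. Put $\psi^\eta_w(\chi)=N^-u_wg$. Since $\eta(u_wg)=\eta(g)$, this is a flow for each fixed $\eta$. Let $\mathcal Y_\eta$ be its vector field.

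The family $\{\mathcal Y_\eta\}$ is invariant under right translation by $G$. The Lie algebra it generates therefore spans a $G$-invariant involutive distribution. This corresponds to a subalgebra of $\g$ which contains $\g_-$ and $E$. Such a subalgebra contains $[E,[E,\g_-]]=\g_+$, so it equals $\g$. Consequently no submanifold of $N^-\backslash G$ of dimension less than $d$ is tangent to all the $\mathcal Y_\eta$.

Define
\[
\Theta(\chi;\boldsymbol\eta,\mathbf w)=\psi^{\eta_d}_{w_d}\circ\dots\circ\psi^{\eta_1}_{w_1}(\chi),\qquad\chi_0=N^-.
\]
Suppose that the composition of the first $j<d$ flows, applied to $\chi_0$, is an immersion near some small $(w_1,\dots,w_j)$. Some $\mathcal Y_{\eta_{j+1}}$ fails to be tangent to its image at some point. At that point, with $w_{j+1}=0$, the composition of $j+1$ flows is an immersion. By induction, $\mathbf w\mapsto\Theta(\chi_0;\boldsymbol\eta,\mathbf w)$ has nonzero Jacobian for some $(\boldsymbol\eta,\mathbf w)$.

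Use rational coordinates on $P^+$ as a chart around $\chi_0$, with Cayley coordinates on the compact factor. Use stereographic coordinates around $\eta_0$. Then $\Theta$ is rational. Its Jacobian in $\mathbf w$ is a quotient of polynomials, and the numerator $J$ can be chosen with $J(\chi_0;\cdot,\cdot)\neq0$. Let $D$ be the degree of $J$.

Choose $\mathcal N$ so small that two conditions hold. First, the polynomial $J(\chi;\cdot,\cdot)$ has norm $\gg1$ for $\chi$ in a compact neighborhood $\mathcal K$ of the closure of the image of $\mathcal N$. Second, $\psi^\eta_w(\chi)$ is smooth in all variables on a neighborhood of the range which occurs below. On that range the Jacobian is $\gg|J|$ in absolute value.

\emph{A Markov chain.} Let $v'$ be a copy of $v$, conditionally independent of it given $y$. We construct triples $(y_j,v_j,v_j')$, for $1\leq j\leq d$, each distributed as $(y,v,v')$.

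Choose the cube $\mathsf x_1$ with the law of $\mathsf x$. Given the cube $\mathsf x_j$, sample $(y_j,v_j,v_j')$ from the law of $(y,v,v')$ conditioned on $\mathsf x=\mathsf x_j$. Let $\mathsf x_{j+1}$ be the cube containing $N^-u_{v_j'}y_j$. It again has the law of $\mathsf x$. Let $\mathsf y_j$ be the cube containing $\eta(y_j)$, and put $w_j=v_j'-v_j$. We identify cubes with their centers.

We have $N^-u_{v_j'}y_j=\psi^{\eta(y_j)}_{w_j}(N^-u_{v_j}y_j)$. Hence
\begin{equation}\label{eq:track}
\mathsf x_{d+1}=\Theta(\mathsf x_1;\mathsf y_1,\dots,\mathsf y_d,w_1,\dots,w_d)+O(2^{-L}),
\end{equation}
and all partial compositions lie in $\mathcal K$.

Let $P$ be the joint law of $\mathsf x_1$, the $\mathsf y_j$ and the $w_j$. Let $Q$ be the law under which these variables are independent, with $\mathsf x_1$ distributed as $\mathsf x$, each $\mathsf y_j$ distributed as $\mathsf y$, and each $w_j$ uniform on $[-2,2]$. The conditional law of $(\mathsf y_j,w_j)$ given all earlier choices depends only on $\mathsf x_j$. Its expected relative entropy with respect to the corresponding factor of $Q$ is at most $\sI(\mathsf x;\mathsf y)+\KL(v|y)+1$. Therefore
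\begin{equation}\label{eq:PQ}
\KL(P\|Q)\leq d(2\ve'L+1).
\end{equation}

\emph{Counting cubes.} Let $\mathcal S$ be a set of at most $2^{(d-\ve)L}$ cubes. Let $\mathcal A$ be the event that the variables lie in the range above, all partial compositions lie in $\mathcal K$, and $\Theta$ is within $C2^{-L}$ of $\mathcal S$.

A polynomial of degree at most $D$ in stereographic coordinates, divided by $(1+|\eta|^2)^D$, is a polynomial of degree at most $D$ on the sphere. Apply (3) to each $\mathsf y_j$ in turn, and the usual sublevel set estimate to each $w_j$. This gives
\[
Q(|J|<2^{-\ve L/2})\ll2^{\ve'L-c'\ve L},
\]
where $c'>0$ depends only on $c$ and $n$.

Now fix $\mathsf x_1$ and the $\mathsf y_j$. By B\'ezout's theorem, the map $\mathbf w\mapsto\Theta$ has bounded multiplicity on its regular points. So the set of $\mathbf w$ for which $\mathcal A$ holds and $|J|\geq2^{-\ve L/2}$ has measure $O(2^{\ve L/2}\cdot2^{-\ve L})$. Thus $Q(\mathcal A)\leq2^{-c''\ve L}$ if $\ve'$ is small, with $c''>0$ depending only on $c$ and $n$.

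Apply \eqref{eq:DV} to $F=\log(1/Q(\mathcal A))\,1_{\mathcal A}$. By \eqref{eq:track} and \eqref{eq:PQ},
\[
\PP(\mathsf x\in\mathcal S)\leq P(\mathcal A)\leq\frac{\KL(P\|Q)+1}{c''\ve L}\leq\ve
\]
once $\ve'$ is small enough. Take $\mathcal S$ to be the set of cubes of probability greater than $2^{-(d-\ve)L}$. We get $\sH(\mathsf x)\geq(1-\ve)(d-\ve)L$, and it remains to rename $\ve$.
\end{proof}

The main statement of this section is the following.

\begin{prop}\label{prop:full}
For every $\ve>0$ there are $\theta,\kappa>0$ such that the following holds for all large integers $T$. Let $x\in X$ and $\Omega\subset[0,1)$ satisfy $\varrho(x)\geq2^{-\kappa T}$ and $|\Omega|\geq2^{-\kappa T}$. Then there are a subset $\Omega'\subset\Omega$ with $|\Omega'|\gg|\Omega|$ and an integer $S\in[\theta T,T]$ such that, for $r$ uniform on $\Omega'$,
\[
\sH(z_t;S)\geq(\dim G-\ve)S\qquad\text{for all }t\in[3T/4,T].
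\]
\end{prop}

\begin{proof}
Let $D$ and $\mathcal N$ be as in Lemma~\ref{lem:chain}, and let $c$ be given by Proposition~\ref{prop:nonconc} for this $D$. Let $\ve'$ be given by Lemma~\ref{lem:chain} for $\ve$ and $c$. We choose parameters
\[
1/R,\qquad\theta,\qquad\theta',\qquad\kappa
\]
in this order, each sufficiently small in terms of $\ve$, $\ve'$ and the preceding ones, with $R$ an integer. Put $L_0=4\lceil\theta T\rceil$. It suffices to prove the conclusion with $O(\ve)$ in place of $\ve$. The proof has three phases.

\subsubsection*{Phase I: a scale at which past and future are independent}
Let $r$ be uniform on $\Omega$, and let $\mathrm{Av}$ denote the average over integers $t\in[T/4,T/2]$. For $s\leq\ell$ put
\[
\Psi(s,\ell)=\mathrm{Av}\,\sH(z_t;\ell,s,0).
\]
By Proposition~\ref{prop:rec}(2), $\E\log(1/\varrho(z_t))\ll\kappa T$. So (E2) and (E5) give $\sH(z_t;p,s,q)\ll p+q+\kappa T$. By (E3), a shift of time gives
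\begin{equation}\label{eq:shift}
\mathrm{Av}\,\sH(z_t;p,s,q)=\Psi(s,p+q)+O(L_0/R^3)\qquad\text{for }p+q\leq2R^{R+1}L_0,
\end{equation}
provided $\theta$ and $\kappa$ are small. The error term in (E4) is also $O(L_0/R^3)$.

The numbers $\Psi(0,R^jL_0)/(R^jL_0)$, for $0\leq j\leq R$, lie in $[0,n]$. Hence there is $L=R^jL_0$, with $j<R$, such that
\begin{equation}\label{eq:pigeon}
\Psi(0,L)\leq R^{-1}\Psi(0,RL)+nL/R.
\end{equation}

For $1\leq i<R$, apply (E4) with $\bb=((i+1)L,L,0)$, $\bb'=(iL,L,L)$ and $\bb_0=(iL,L,0)$. With \eqref{eq:shift}, this shows that $i\mapsto\Psi(L,iL)$ is concave up to errors $O(L/R^3)$. Therefore
\begin{align*}
\Psi(L,2L)-\Psi(L,L)&\geq R^{-1}\bigl(\Psi(L,(R+1)L)-\Psi(L,L)\bigr)-O(L/R)\\
&\geq R^{-1}\Psi(0,RL)-O(L/R)\\
&\geq\Psi(0,L)-O(L/R).
\end{align*}
The second line uses (E2) and $\Psi(L,L)\ll L$, and the third uses \eqref{eq:pigeon}. Define
\[
\mathcal I(z)=\sH(z;L,L,0)+\sH(z;0,0,L)-\sH(z;L,L,L)-\sH(z;0,0,0).
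\]
By \eqref{eq:shift} we have proved that
\begin{equation}\label{eq:indep}
\mathrm{Av}\,\mathcal I(z_t)\leq CL/R.
\end{equation}

\subsubsection*{Phase II: almost full dimension at one time}
Fix a large integer $j_0$, and put $y^t=a^tu_{r_{t+j_0}}x$. Then $z_t=u_vy^t$ with $0\leq v<2^{-j_0}$. By Proposition~\ref{prop:rec}(2), there is a compact set, depending only on $X$, which contains $y^t$ with probability at least $\frac12$ on average over $t$.

Partition this set into $O(1)$ small pieces. If the pieces are small and $j_0$ is large, each piece has a base point $g_*\Gamma$ with the following property. Whenever $y^t$ is in the piece, $y^t$ and $z_t$ lift to points $yg_*$ and $zg_*$ with $y,z\in\mathcal N$, in a ball which injects into $X$. Regard the complement of the compact set as one more piece.

Conditioning on the piece containing $y^t$ changes each entropy by $O(1)$ on average. By (E4), the conditional value of $\mathcal I(z_t)$ is at least $-C(1+\E\log(1/\varrho(z_t)))$, where the expectation is conditional. So its negative part has average $O(\kappa T)$.

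The pairs consisting of a time and a small piece of probability $\gg1$ have total weight at least $\frac14$. By \eqref{eq:indep}, one of these pairs has conditional value $\mathcal I(z_t)\leq CL/R$. Denote its time by $t_0$, and let $\Omega'\subset\Omega$ be the corresponding event. From now on $r$ is uniform on $\Omega'$.

In the lifted piece, cells of types $(L,L,0)$, $(0,0,L)$ and $(L,L,L)$ are equivalent, up to bounded multiplicity, to $\mathsf x$, to $\mathsf y$ and to the pair $(\mathsf x,\mathsf y)$ of Lemma~\ref{lem:chain}. We check the hypotheses of that lemma.
\begin{enumerate}
\item As in \eqref{eq:defect}, $\KL(v|y)\leq\kappa T+O(1)\leq\ve'L$.
\item We have $\sI(\mathsf x;\mathsf y)=\mathcal I(z_{t_0})+O(1)\leq\ve'L$, by the choice of $R$.
\item The point $\eta(y)$ is the image of $\eta(\tilde y_{t_0})$ under one of $O(1)$ fixed elements of $G$. Proposition~\ref{prop:nonconc} applies at time $t_0\geq T/4$ for all $s\leq L$. Conditioning on $\Omega'$ costs a factor $O(2^{\kappa T})$, which is absorbed in $2^{\ve'L}$.
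\end{enumerate}
The lemma gives $\sH(z_{t_0};L,L,0)\geq(d-\ve)L-O(1)$. Put $t_1=t_0+L/2\leq3T/4$ and $S=L/4$. By (E3) and (E2),
\begin{align*}
\sH(z_{t_1};2S)&\geq\sH(z_{t_1};L/2,L,L/2)-(L/2)\dim\g_0-O(1)\\
&\geq2S\dim G-O(\ve S).
\end{align*}
By (E2) again,
\[
\Phi_S(z_{t_1})\geq\frac{\dim G}S\sum_{S<s\leq2S}s-O(\ve S).
\]

\subsubsection*{Phase III: all later times}
Let $t\in[3T/4,T]$. Pass from $t_1$ to $t$ in $O(1/\theta')$ steps, each of length at most $\theta'T$, and apply Proposition~\ref{prop:mono} at each step. By \eqref{eq:defect}, the relative entropy term is $O(\kappa T)$. By Proposition~\ref{prop:rec}(1), the probability in the error term is at most $2^{O(\kappa T)-cS}\leq1/T$. Since $S\geq\theta T$, the total loss is
\[
O\Bigl(\frac{\kappa T}{\theta'}+\frac{\theta'T}{\theta}\Bigr)=O(\ve S).
\]
Finally, (E2) gives $\sH(z_t;s)\leq\sH(z_t;S)+(s-S)\dim G+O(1)$ for $s\geq S$. Hence the lower bound for $\Phi_S(z_t)$ implies $\sH(z_t;S)\geq(\dim G-O(\ve))S$.
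\end{proof}

\section{Proofs of the main theorems}

We first treat points which are not too close to an obstacle.

\begin{prop}\label{prop:core}
There is $\kappa_2>0$ such that for all integers $T\geq1$, all $x\in X$ with $\varrho(x)\geq2^{-\kappa_2T}$, and all bounded Lipschitz functions $f$,
\[
\Bigl|\int_0^1f(a^Tu_rx)\dd r-\int f\dd m_X\Bigr|\ll2^{-\kappa_2T}\|f\|_\Lip.
\]
\end{prop}

\begin{proof}
We may assume that $T$ is large, and that $f$ is real with mean zero and $\|f\|_\Lip\leq1$. Let $\theta,\kappa$ be given by Proposition~\ref{prop:full} for $\ve=\ve_0$. Take $\kappa_2\leq\kappa$ small in terms of $\ve_0\theta$, and put $\lambda=2^{-\kappa_2T}$.

Suppose that the integral is at least $2\lambda$ in absolute value. For $r$ uniform on $[0,1)$, consider the martingale
\[
M_t=\E\bigl(f(z_T)\mid r_t\bigr)=\int_{-v_t}^{1-v_t}f(a^{T-t}u_wz_t)\dd w,\qquad0\leq t\leq T.
\]
Let $\Omega$ be the set of $r$ for which $|M_t|\geq\lambda$ for all $t$. Stopping at the first time when $|M_t|<\lambda$ gives $2\lambda\leq|M_0|\leq\lambda+|\Omega|$. Thus $|\Omega|\geq\lambda$.

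Proposition~\ref{prop:full} provides $\Omega'$ and $S$. We may assume $S\leq T/2$, as is clear from its proof. Let $r$ be uniform on $\Omega'$, and put $t=T-\lfloor S/2\rfloor$. Then
\[
f^*(z_t)\geq|M_t|\geq\lambda\geq2^{-\ve_0S}.
\]
By Proposition~\ref{prop:rec}(2), $\E\log(1/\varrho(z_t))\leq C\kappa_2T\leq\ve_0S$. So Proposition~\ref{prop:end} gives $\sH(z_t;S)<(\dim G-\ve_0)S$. This contradicts Proposition~\ref{prop:full}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
We may assume that $R$ is large. Suppose that (2) fails. By \eqref{eq:phi}, every obstacle satisfies $\max_{r\in[0,T]}\|u_r\phi_\ob(g)\|\gg R$. Put $j=\lfloor\frac12\log R\rfloor$. Then the hypothesis of Proposition~\ref{prop:lin} holds. So the points $x_r=a^{-j}u_rx$ satisfy $\varrho(x_r)\geq2^{-\kappa_2j}$ for all $r\in[0,T]$ outside a set of measure $O(2^{-c\kappa_2j}T)$. For these $r$, Proposition~\ref{prop:core} gives
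\[
2^{-j}\int_0^{2^j}f(u_{r+w}x)\dd w=\int_0^1f(a^ju_wx_r)\dd w=\int f\dd m_X+O(2^{-\kappa_2j}\|f\|_\Lip).
\]
Average over $r\in[0,T]$. The average of the left side differs from $\frac1T\int_0^Tf(u_rx)\dd r$ by $O(2^j\|f\|_\Lip/T)$, and $2^j/T\leq R^{-1/2}$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:translates}]
Suppose that $\varrho(x)>Re^{-t}$, where $x=g\Gamma$ and $R$ is large. The integral in (1) is the average of $f$ over the $U$-orbit of $a_tx$ of length $e^t$. Considering the top weight component, we find for every obstacle that
\[
\max_{r\in[0,1]}\|a_tu_r\phi_\ob(g)\|\gg e^t\|\phi_\ob(g)\|\geq R.
\]
By \eqref{eq:phi}, alternative (2) of Theorem~\ref{thm:orbits} fails for this orbit with $R^{1/2}$ in place of $R$. So its alternative (1) holds.
\end{proof}

\end{document}
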